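\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hb}{\overline{H}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Gr}{Gr}
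\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Complexity of the cohomology of character varieties]{On the complexity of the cohomology of parabolic $\mathrm{Sp}_{2n}$-character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Non-abelian Hodge theory puts a pure Hodge structure on the cohomology of a generic parabolic character variety. For $\GL_n$ this Hodge structure is built from the $H^1$ of the underlying curve. We prove that nothing similar holds outside type $A$. For $\Sp_{2n}$ with $n\geq2$ and a very general curve of genus $g\geq5$, the Hodge structure is not of abelian type, and it cannot be obtained by tensor operations from varieties of dimension less than $g-4$. For every simple adjoint group not of type $A$, it is not of abelian type when $g$ is large. So Markman's generation theorem has no analogue for these groups, even if classes coming from arbitrary auxiliary curves are allowed. The proof finds moduli spaces of branched covers in the fixed locus of the scaling action, and studies the action of Dehn twists on their cohomology.
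\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g$, let $D\subset X$ be a set of $k$ points, and let $G$ be a complex reductive group. Given regular semisimple conjugacy classes $\mathcal{C}_1,\dots,\mathcal{C}_k$, the \emph{parabolic $G$-character variety} is
\[
\M_B(G)=\Big\{(A_1,B_1,\dots,A_g,B_g,C_1,\dots,C_k)\ \Big|\ \prod_{i=1}^g[A_i,B_i]\prod_{j=1}^kC_j=1,\ C_j\in\mathcal{C}_j\Big\}/\!/G .
\]
For generic classes of finite order it is homeomorphic to a moduli space $\M(G)$ of stable parabolic Higgs bundles on $(X,D)$ (\cite{Si90}, \cite{BGM}). The cohomology of $\M_B(G)$ therefore carries two Hodge structures. One is mixed and comes from the affine variety $\M_B(G)$. The other is pure, comes from $\M(G)$, and varies with the curve.

The first structure can be approached by counting points. Hausel, Letellier and Rodriguez-Villegas computed its $E$-polynomial for $\GL_n$ (\cite{HRV}, \cite{HLRV}). Camb\`o \cite{Ca} treated $\Sp_{2n}$ with one puncture, and Giannini, Kamgarpour, Nam and Whitbread \cite{GKNW} treated all groups with connected centre. In each case the answer is a palindromic polynomial in one variable, and type $A$ does not stand out.

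To pass from an $E$-polynomial to the cohomology itself, one has so far used the second structure. In type $A$ it is as simple as it could be. Markman \cite{Ma} proved that, without punctures and for coprime rank and degree, the cohomology ring for $\GL_n$ is generated by the K\"unneth components of the Chern classes of the universal bundle. The motive is generated by that of $X$ \cite{HP}. The formulas of Schiffmann \cite{Sch} and Mellit \cite{Me} for the Betti numbers come from expressions in the zeta function of $X$, and such expressions hold motivically \cite{FSS}. For $\mathrm{SL}_n$ one must add the Prym varieties of cyclic covers of $X$ (\cite{Hi}, \cite{Go}, \cite{MS21}), but the Hodge structure is still built from curves.

It is natural to look for the same picture for other groups. The authors of \cite{GKNW} ask for a reductive analogue of Markman's theorem, which underlies the proofs of $P=W$ for $\GL_n$ (\cite{MS24}, \cite{HMMS}). A proof of $P=W$ for reductive groups has recently been given by Su \cite{Su}. We are not aware of any description of the pure Hodge structure beyond type $A$.

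In this paper we show that the picture is false for every simple adjoint group outside type $A$. Except possibly for $G_2$, no enlargement of it by varieties of bounded dimension can repair it.

Define the \emph{complexity} $c(Y)$ of a variety $Y$ to be the least $d$ such that $\Gr^WH^*(Y,\Q)$ can be obtained from the cohomology of smooth projective varieties of dimension at most $d$ by sums, tensor products, duals, Tate twists and direct summands. Thus $c(Y)\leq1$ means that the cohomology of $Y$ is \emph{of abelian type}. By the results above, $c(\M(\GL_n))\leq1$ for all $g$, $k$ and $n$. For $k=0$ or non-generic weights, $\M(G)$ denotes the stable locus.

\begin{thmA}
Let $n\geq2$, let $\alpha\geq2$ be even, and let $(X,D)$ be very general. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $g\geq\alpha+3$;
\item[(b)] $k\geq2\alpha+5$, and $g\geq2$ or $n=2$.
\end{enumerate}
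Then $c(\M(\Sp_{2n}))\geq\alpha$, for every choice of weights.
\end{thmA}

In particular, the Hodge structure that non-abelian Hodge theory puts on the cohomology of the varieties of \cite{Ca} has complexity at least $g-4$, and it is not of abelian type once $g\geq5$.

\begin{thmB}
Let $G$ be a simple adjoint group not of type $A$. There is a constant $C_G$ with the following property. If $g\geq C_G$, the pair $(X,D)$ is very general and the weights are small, then $c(\M(G))\geq2$. If moreover $G\neq G_2$, then $c(\M(G))\geq g/C_G$.
\end{thmB}

\begin{cor*}
Let $G$ be simple and adjoint, let $k\geq1$, and let the weights be small and generic. The cohomology of $\M(G)$ is of abelian type for all pointed curves if and only if $G$ is of type $A$.
\end{cor*}

\begin{cor*}
In the situation of either theorem, the ring $H^*(\M(G),\Q)$ is not generated by K\"unneth components of algebraic classes on products $\M(G)\times Y$ with $Y$ a smooth projective curve. For generic weights, the class of $\M(G)$ in the Grothendieck ring of Hodge structures is not a polynomial in the classes of curves and their symmetric powers.
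\end{cor*}

\noindent The first statement remains true for all $Y$ of dimension less than $c(\M(G))$. See Corollaries \ref{cor:type}, \ref{cor:markman} and \ref{cor:formula}.

The source of the phenomenon is that, outside type $A$, some nilpotent elements of $\fg$ have disconnected centralizer in the adjoint group. A Higgs field generically of such a type defines a double or triple cover of $X$, and its branch points move. Following Hitchin \cite{Hi}, we reach the cohomology of these families of covers through the fixed locus of the scaling action. For $\Sp_4$ the relevant components are the spaces of quadratic pairs of Gothen and Oliveira \cite{GO}. Our choice of components was suggested by the Shintani zeta functions that occur in the trace formulas for $\Sp_4$ and $G_2$ (\cite{HW}, \cite{FHW}).

We then bound the complexity from below by the nilpotency order of a multitwist on the Lie algebra of the monodromy group. Obstructions read from the adjoint Hodge structure go back to Deligne \cite[\S7]{De72} and were developed by Schoen \cite{Sn}. For double covers we use a Picard--Lefschetz computation in the spirit of Looijenga's work on Prym representations \cite{Lo}. For triple covers we use the Lawrence--Krammer representation.

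We do not compute the Betti numbers of $\M(G)$. We also do not treat small values of $(g,k)$, and we do not know whether the complexity is unbounded for $G_2$.

Section \ref{sec:prelim} collects the tools from Hodge theory and braid groups. Section \ref{sec:covers} studies the monodromy of moduli spaces of branched covers. Section \ref{sec:higgs} finds these spaces inside $\M(G)$, and Section \ref{sec:main} proves the theorems and their corollaries.

\section{Preliminaries}\label{sec:prelim}

Cohomology has rational coefficients unless otherwise stated. We identify the cohomology of a separated Deligne--Mumford stack with that of its coarse space.

\subsection{Complexity and torus actions}

Let $\mathcal{H}_d$ be the smallest full subcategory of polarizable rational Hodge structures that contains $\Q(1)$ and the cohomology of all smooth projective varieties of dimension at most $d$, and is closed under sums, tensor products, duals and direct summands. Then $c(Y)$ is the least $d$ with $\Gr^WH^*(Y)\in\mathcal{H}_d$. Since polarizable Hodge structures are semisimple, $\mathcal{H}_d$ is closed under subquotients.

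\begin{lem}\label{lem:torus}
Let $\M$ be a smooth separated Deligne--Mumford stack of finite type with an action of $\C^\times$, and let $U$ be an open substack of the fixed locus. If a pure Hodge structure $H$ of weight $m$ is a subquotient of $H^m(U)$, then $H\in\mathcal{H}_{c(\M)}$.
\end{lem}

\begin{proof}
The fixed locus $F$ is smooth. By the localization theorem, $H^j_{\C^\times}(\M)\to H^j_{\C^\times}(F)$ is an isomorphism of mixed Hodge structures for large $j$. For $j=m+2l$ the target contains $H^m(F)(-l)$. The source has a finite filtration whose graded pieces are subquotients of Tate twists of $H^*(\M)$. So $\Gr^WH^m(F)\in\mathcal{H}_{c(\M)}$.

Put $Z=F\setminus U$. By Poincar\'e duality, $H^{m+1}_Z(F)$ has weights at least $m+1$. Hence $\Gr^W_mH^m(F)\to\Gr^W_mH^m(U)$ is surjective.
\end{proof}

\subsection{Height of a multitwist}

Let $\rho$ be a finite-dimensional complex representation of a group $\Gamma$, and let $\fm$ be the Lie algebra of the Zariski closure of $\rho(\Gamma)$. For $T\in\Gamma$, the logarithm $N$ of the unipotent part of $\rho(T)$ lies in $\fm$.

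\begin{defn}
The \emph{height} of $T$ on $\rho$ is the largest $h$ such that $(\ad N)^h\neq0$ on $\fm$. It is $0$ if $\fm=0$.
\end{defn}

\begin{rem}\label{rem:height}
The height does not increase if we restrict to a subgroup containing $T$, or if we pass to a direct sum of subquotients of $\rho$. Indeed, $\fm$ is then replaced by a subalgebra or by a quotient. The height is unchanged by twisting $\rho$ with a character of finite order.
\end{rem}

A \emph{multitwist} is a product of right Dehn twists about disjoint simple closed curves in $X\setminus D$. It is the monodromy of a punctured disc in the moduli space $M_{g,k}$. We call a point of $M_{g,k}$ \emph{very general} for a variation of Hodge structure if it is Hodge generic. This excludes a countable union of proper closed analytic subsets.

\begin{prop}\label{prop:criterion}
Let $\bH$ be a polarizable variation of Hodge structure of geometric origin on $M_{g,k}$. If a very general fibre of $\bH$ lies in $\mathcal{H}_d$, then every multitwist has height at most $2d$ on $\bH$.
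\end{prop}

\begin{proof}
The Mumford--Tate group of the fibre is a quotient of that of $\Q(1)\oplus\bigoplus_iH^*(Y_i)$, for some smooth projective $Y_i$ of dimension at most $d$. So its Lie algebra has only Hodge types $(p,-p)$ with $|p|\leq d$.

At a Hodge generic point, the connected monodromy group is a normal subgroup of the Mumford--Tate group (\cite[Proposition 7.5]{De72}, \cite[Theorem 1]{An}). Hence $\fm$ underlies a subvariation of $\mathrm{End}\,\bH$ with the same bound on Hodge types. By the monodromy theorem \cite[Theorem 6.1]{Sm}, the logarithm of a local monodromy acts on this subvariation with vanishing $(2d+1)$-st power.
\end{proof}

\subsection{Middle homology}

Let $Y$ be an oriented manifold of real dimension $2\beta$. Let $\bL$ be a local system on $Y$ with a flat pairing, which may be bilinear or Hermitian. We write
\[
\Hb(Y,\bL)=H_\beta(Y,\bL)/(\text{radical of the intersection pairing}).
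\]
If the pairing on $\bL$ is non-degenerate, Poincar\'e duality identifies this space with the image of $H^\beta_c(Y,\bL)\to H^\beta(Y,\bL)$.

Suppose that $Y$ is a smooth algebraic variety and $\bL$ is a polarized variation of weight $w$ of geometric origin. Then $\Hb(Y,\bL)$ is a pure Hodge substructure of $H^\beta(Y,\bL)$ of weight $w+\beta$. In a topologically locally trivial family it forms a polarizable variation. Leray spectral sequences are compatible with mixed Hodge structures, and they degenerate for smooth projective morphisms. For these facts see \cite{De68} and \cite{Sa}.

\begin{lem}\label{lem:open}
Let $Y'\subset Y$ be open, and let $\bL'\to\bL|_{Y'}$ be a morphism that multiplies the pairing by a non-zero constant. Then $\Hb(Y',\bL')$ is a subquotient of $\Hb(Y,\bL)$, equivariantly for any group acting on these data.
\end{lem}

\begin{proof}
The map $H_\beta(Y',\bL')\to\Hb(Y,\bL)$ multiplies the intersection pairing by the same constant. So its kernel lies in the radical.
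\end{proof}

\subsection{The Lawrence--Krammer representation}

Let $C_2(\Sigma)$ be the space of unordered pairs of distinct points of a surface $\Sigma$. Take for $\Sigma$ a disc with four punctures. Let $\bL_{q,t}$ be the rank one local system on $C_2(\Sigma)$ with monodromy $q$ when a point circles a puncture, and $t$ when the two points are exchanged by a half twist.

The braid group $\langle\sigma_1,\sigma_2,\sigma_3\rangle$ acts on the homology of $\bL_{q,t}$ \cite{La}. For generic $(q,t)$ this homology is concentrated in degree two. There it is isomorphic to Krammer's six-dimensional representation (\cite{Bi}, \cite{Kr}, \cite{PP}), whose parameter $s$ equals $\pm t^{\pm1}$ according to conventions. At $q=-1$, Krammer's matrices are as follows.
\[
\begin{array}{c|ccc}
 & \sigma_1 & \sigma_2 & \sigma_3\\ \hline
x_{12} & s\,x_{12} & 2x_{12}-x_{13} & x_{12}\\
x_{13} & 2s\,x_{12}-x_{23} & x_{12}-2s\,x_{23} & 2x_{13}-x_{14}\\
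x_{14} & 2s\,x_{12}-x_{24} & x_{14}-4s\,x_{23} & x_{13}+2s\,x_{34}\\
x_{23} & x_{13}+2x_{23} & s\,x_{23} & 2x_{23}-x_{24}\\
x_{24} & x_{14}+2x_{24} & 2s\,x_{23}-x_{34} & x_{23}-2s\,x_{34}\\
x_{34} & x_{34} & x_{24}+2x_{34} & s\,x_{34}
\end{array}
\]

\begin{prop}\label{prop:LK}
Let $t$ be a root of unity with $t^2\neq1$. Then $\sigma_1^2\sigma_3^2$ has height at least $4$ on the representation $\Hb(C_2(\Sigma),\bL_{-1,t})$ of the pure braid group.
\end{prop}

\begin{proof}
View $\Sigma$ as $\mathbb{P}^1$ minus five points $p_i$. The space of ordered pairs is affine, and blowing up the points $(p_i,p_i)$ in $\mathbb{P}^1\times\mathbb{P}^1$ gives a normal crossing compactification. The monodromy of $\bL_{-1,t}$ around each boundary divisor is $-1$ or $t^{\pm2}$, so it is never trivial. Hence the homology is concentrated in degree two, and the intersection pairing is non-degenerate.

The alternating trace of a braid on homology is a Laurent polynomial in $q$ and $t$. So $\Hb$ has the same character, and the same semisimplification, as the representation in the table. Note that $s\neq\pm1$.

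The logarithm of the unipotent part of $\sigma_i$ is $N_i=(\sigma_i-1)(\sigma_i-s)/(1-s)$, and $N_i^2=0$. Put $u_j=2s\,x_{12}+(1-s)(x_{1j}+x_{2j})$ for $j=3,4$. From the table,
\[
N_1x_{2j}=-N_1x_{1j}=\frac{u_j}{1-s},\qquad N_1x_{12}=N_1x_{34}=0,\qquad N_1N_3=N_3N_1=a\otimes a^*.
\]
Here $a=x_{13}+x_{23}-x_{14}-x_{24}$, and the functional $a^*$ is $-1$ on $x_{13},x_{14}$, is $1$ on $x_{23},x_{24}$, and is $0$ on $x_{12},x_{34}$.

The element $Y=\sigma_2N_1\sigma_2^{-1}$ lies in the Lie algebra $\fm$ of the pure braid group. We have
\[
\sigma_2^{-1}a=-x_{12}+2x_{13}+(4+s^{-1})x_{23}-x_{14}-2x_{24}-x_{34},
\]
so $(1-s)N_1\sigma_2^{-1}a=(2+s^{-1})u_3-u_4$. Moreover $a^*(\sigma_2u_3)=s(1+s)$ and $a^*(\sigma_2u_4)=(2s-1)(1+s)$. Therefore
\[
a^*(Ya)=\frac{2(1+s)}{1-s}\neq0 .
\]

For $N=N_1+N_3$ we have $N^3=0$ and $N^2=2\,a\otimes a^*$, so $(\ad N)^4Y=6N^2YN^2$. Since $(N^2Y)^2$ has non-zero trace, $N^2YN^2$ remains non-zero on the semisimplification. We conclude by Remark \ref{rem:height}.
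\end{proof}

\section{Moduli spaces of branched covers}\label{sec:covers}

Throughout this section $\alpha\geq2$ is an even integer.

\subsection{A local model}\label{subsec:local}

Let $\Sigma$ be a disc with holes $I_1,\dots,I_4,J_1,\dots,J_{2\alpha}$, and let $\widehat\Sigma$ be obtained by filling in the holes $I_i$. Let $\Gamma_\Sigma$ be the mapping class group of $\Sigma$, with the boundary fixed pointwise.

For $z\in\widehat\Sigma$, let $\chi_0$ be the rank one local system on $\widehat\Sigma\setminus z$ with monodromy $-1$ around $z$ and around each $J_j$. We trivialize it at a point of the outer boundary. The spaces $H_1(\widehat\Sigma\setminus z,\chi_0)$ form a local system $\bV_0$ of rank $2\alpha$ on $\widehat\Sigma$, with a symplectic pairing. Let $\kappa$ be a rank one local system on $\Sigma$ with monodromy $-1$ around each $I_i$ and $\pm1$ around each $J_j$. Put
\[
\bW=\kappa\otimes\Lambda^\alpha\bV_0|_\Sigma .
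\]

Choose a small disc $\Delta\subset\widehat\Sigma$ containing the holes $I_i$ and a base point $z_0$. Choose disjoint arcs outside $\Delta$ joining $J_{2j-1}$ to $J_{2j}$, for $1\leq j\leq\alpha$. Let $d_j$ be a curve enclosing the $j$-th arc and its two holes. Let $T\in\Gamma_\Sigma$ be the multitwist about $d_1,\dots,d_\alpha$.

\begin{prop}\label{prop:local}
The height of $T$ on the representation $\Hb(\Sigma,\bW)$ of $\Gamma_\Sigma$ is at least $2\alpha$.
\end{prop}

\begin{proof}
\emph{Step 1: the fibre at $z_0$.} The local system $\chi_0$ is trivial along $d_j$, so $d_j$ defines a class $\delta_j$ in the fibre of $\bV_0$ at $z_0$. Join $z_0$ to each $J_{2j-1}$ by an arc, so that all the arcs chosen are disjoint except at common ends. A curve enclosing the arc to $J_{2j-1}$ defines a class $\epsilon_j$. Then $\langle\delta_i,\delta_j\rangle=0$, and $\langle\delta_i,\epsilon_j\rangle$ is $\pm2$ for $i=j$ and $0$ otherwise. So the $\delta_j$ and $\epsilon_j$ form a basis.

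Let $\nu$ be the logarithm of the unipotent part of $T$ on the fibre of $\bW$ at $z_0$. It is the derivation that kills each $\delta_j$ and sends $\epsilon_j$ to a non-zero multiple of $\delta_j$. Hence $\nu^{\alpha+1}=0$, and the image of $\nu^\alpha$ is the line spanned by $\delta=\delta_1\wedge\dots\wedge\delta_\alpha$.

Let $\gamma_j$ be the loop in which $z$ follows the arc to $J_{2j-1}$ and circles that hole. It acts on $\bV_0$ as a non-trivial transvection in $\epsilon_j$. Number the arcs so that $\gamma=\gamma_\alpha\cdots\gamma_1$ is a simple loop. Since $\gamma_l$ fixes $\delta_j$ for $l\neq j$, we get
\[
\gamma\delta_j=\delta_j+c_j\epsilon_j+\sum_{l>j}c_{lj}\epsilon_l,\qquad c_j\neq0 .
\]
So the matrix $(\langle\delta_i,\gamma\delta_j\rangle)$ is triangular with non-zero diagonal entries, and
\begin{equation}\label{eq:det}
\langle\delta,\gamma\delta\rangle\neq0 .
\end{equation}

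\emph{Step 2: an element of the Lie algebra.} For an embedded arc $e$ joining two of the holes $I_i$, let $c_e$ be a curve enclosing the arc and the two holes. It bounds a disc in $\widehat\Sigma$, and $\kappa$ has monodromy $(-1)^2$ along it. So $\bW$ is trivial along $c_e$, and each flat section $w$ gives a class $c_e\otimes w\in H_1(\Sigma,\bW)$.

By the Picard--Lefschetz formula, the Dehn twist about $c_e$ acts as $1+N_e$, where
\[
N_e(u)=\pm\,c_e\otimes(u\cdot c_e).
\]
Here $u\cdot c_e$ is the intersection number, which is a flat section of $\bW$ along $c_e$. In particular $N_e^2=0$ and $N_e\in\fm$.

Suppose that two arcs $e$ and $e'$ have one end in common and are otherwise disjoint. Then $c_e$ and $c_{e'}$ cross twice, with opposite signs. The coefficients at the two crossings differ by the monodromy $-1$ around the common hole. So $(c_e\otimes w)\cdot c_{e'}=\pm2w$.

Choose disjoint arcs $e_1$ from $I_1$ to $I_2$ and $e_2$ from $I_3$ to $I_4$ inside $\Delta$. Choose an arc $e$ that starts at $I_1$, follows the simple loop $\gamma$ and ends at $I_3$, and is otherwise disjoint from $e_1$ and $e_2$. For $Y\in\mathrm{End}\,\Hb(\Sigma,\bW)$, define a bilinear form on the fibre of $\bW$ at $z_0$ by
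\[
\Phi_Y(w,w')=\langle c_{e_2}\otimes w',\,Y(c_{e_1}\otimes w)\rangle .
\]
The formulas above give $\Phi_{N_e}(w,w')=\pm4\langle w',\gamma w\rangle$.

\emph{Step 3.} Let $N$ be the logarithm of the unipotent part of $T$ on $\Hb(\Sigma,\bW)$. It is skew for the intersection pairing. Since $T$ is supported away from $\Delta$, we have $N(c_{e_i}\otimes w)=c_{e_i}\otimes\nu w$. Hence
\[
\Phi_{[N,Y]}(w,w')=-\Phi_Y(\nu w,w')-\Phi_Y(w,\nu w').
\]
Iterating this $2\alpha$ times and using $\nu^{\alpha+1}=0$, we find
\[
\Phi_{(\ad N)^{2\alpha}N_e}(w,w')=\pm4\binom{2\alpha}{\alpha}\langle\nu^\alpha w',\gamma\nu^\alpha w\rangle .
\]
By \eqref{eq:det} this form is non-zero.
\end{proof}

\subsection{Double covers}\label{subsec:double}

Fix an integer $\beta$ and a decomposition $D=D_I\sqcup D_J\sqcup D_0$ of one of two kinds:
\begin{enumerate}
\item[(a)] $g\geq\alpha+3$, $D_I=D_J=\emptyset$ and $\beta=2$;
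\item[(b)] $|D_I|=4$, $|D_J|=2\alpha+1$ and $\beta=1$.
\end{enumerate}
Let $B$ be the stack of smooth double covers $\pi:S\to X$ branched at $D_J$ and at $\beta$ further points outside $D_I\cup D_J$, with a chosen point of $S$ over each point of $D_I$. Its coarse space is finite \'etale over the configuration space $C$ of $\beta$ unordered points of $X\setminus(D_I\cup D_J)$.

Let $\bV$ be the local system on $B$ whose fibre is the anti-invariant part of $H^1(S)$. Since $\alpha$ is even, $\Lambda^\alpha\bV$ descends to the coarse space. Let $\bL$ be its direct image on $C$, and put
\[
\bH_\alpha=\Hb(C,\bL)\subset H^\beta(B,\Lambda^\alpha\bV).
\]
As $(X,D)$ varies, this is a polarizable variation of weight $\alpha+\beta$ on $M_{g,k}$.

\begin{prop}\label{prop:double}
Some multitwist has height at least $2\alpha$ on $\bH_\alpha$.
\end{prop}

\begin{proof}
We embed $\Sigma$ in $X\setminus D$ and show that $\Hb(\Sigma,\bW)$ is a $\Gamma_\Sigma$-subquotient of $\bH_\alpha$, up to a sign character. The result then follows from Proposition \ref{prop:local} and Remark \ref{rem:height}.

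A double cover is given by a quadratic character $\chi$ of the homology of the complement of its branch points. The fibre $\bV_\chi$ of $\bV$ is the first homology of this complement with coefficients in $\chi$.

\emph{Case} (b). Let $\widehat\Sigma$ be a disc in $X$ with small discs around $2\alpha$ points of $D_J$ removed, chosen so that it meets $D$ exactly in $D_I$. Remove small discs around the points of $D_I$ to obtain $\Sigma$. When the moving branch point $z$ lies in $\Sigma$, every $\chi$ restricts to $\chi_0$ on $\widehat\Sigma\setminus z$. So we have maps $\Lambda^\alpha\bV_0\to\Lambda^\alpha\bV_\chi$ preserving the pairings. They are canonical because $\alpha$ is even.

Join the points of $D_I$ to the outer boundary by paths in $\widehat\Sigma$. The chosen points of $S$ are then described by four signs, defined up to a simultaneous change. Let $f$ be their product, a function on the fibre of $B$ over $z$. It changes sign when $z$ circles a point of $D_I$, and not when $z$ circles a point of $D_J$. So it spans a local system $\kappa$ as in \S\ref{subsec:local}.

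Summing the above maps over the fibre with weights $f$ gives a morphism $\bW\to\bL|_\Sigma$, which multiplies the pairing by a positive integer. The group $\Gamma_\Sigma$ preserves $f$ up to sign. Now apply Lemma \ref{lem:open}.

\emph{Case} (a). Choose disjoint subsurfaces $X_1$ and $E$ of $X\setminus D$, of genus $\alpha+2$ and $1$, each with one boundary component. Remove $\alpha+2$ annuli from $X_1$ to obtain $\Sigma$, in such a way that each annulus joins two holes $I_i$ or two holes $J_j$. For each annulus choose a closed curve $b_l$ in $X_1$ that crosses it once and misses the other annuli. We work on the open set $\Sigma\times E\subset C$, where the branch points are $z\in\Sigma$ and $z'\in E$.

Let $\Xi$ be the set of characters $\chi$ that equal $1$ around the holes $I_i$ and $-1$ around the holes $J_j$. It is non-empty and stable under monodromy. Put $f(\chi)=\prod_l\chi(b_l)$ on $\Xi$. When $z$ circles a hole, it crosses exactly one $b_l$ an odd number of times, so $f$ changes sign. Moving $z'$ in $E$ does not change $f$. Thus $f$ spans a local system $\kappa$ with monodromy $-1$ around every hole. As before we obtain a morphism
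\[
\bW'=\kappa\otimes\Lambda^\alpha H_1(\Sigma\setminus z,\chi_0)\longrightarrow\bL|_{\Sigma\times E},
\]
where $\bW'$ is constant along $E$. It multiplies the pairing by $|\Xi|$ and is $\Gamma_\Sigma$-equivariant up to sign. By Lemma \ref{lem:open} and the K\"unneth formula, $\Hb(\Sigma,\bW')\otimes H_1(E)$ is a subquotient of $\bH_\alpha$. The group $\Gamma_\Sigma$ acts trivially on $H_1(E)$.

Finally, filling in the holes $I_i$ gives a surjection $\bW'\to\bW$ that preserves the pairings. The loop around $J_1$ acts on $H_1(\Sigma\setminus z,\chi_0)$ by a transvection, so it acts on $\bW'$ as minus a unipotent operator. Hence the kernel of $\bW'\to\bW$ has no coinvariants, and $H_1(\Sigma,\bW')\to H_1(\Sigma,\bW)$ is surjective. It follows that $\Hb(\Sigma,\bW')=\Hb(\Sigma,\bW)$.
\end{proof}

\subsection{Triple covers}\label{subsec:triple}

Let $B_3$ be the space of connected triple covers of $X$ with exactly two branch points, both simple. It is a finite \'etale cover of $C_2(X)$. The fibre over $\{z_1,z_2\}$ consists of the conjugacy classes of surjections $\rho:\pi_1(X\setminus\{z_1,z_2\})\to S_3$ that send the loops around the $z_i$ to transpositions. Put $\bH'=\Hb(B_3,\Q)\subset H^2(B_3)$. This is a polarizable variation of weight two.

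\begin{prop}\label{prop:triple}
If $g\geq3$, some multitwist has height at least $4$ on $\bH'$.
\end{prop}

\begin{proof}
Write $X=X_0\cup X_1$, where $X_1\subset X\setminus D$ has genus two and the two pieces meet along one circle. Remove two annuli from $X_1$ to obtain a disc $\Sigma$ with four holes, and choose curves $b_1,b_2$ crossing the annuli as before. Since $X_0$ has positive genus, there is a surjection $\rho_0:\pi_1(X_0)\to S_3$ that sends the boundary to a $3$-cycle.

For $\{z_1,z_2\}\in C_2(\Sigma)$, let $\Xi$ be the set of those $\rho$ that extend $\rho_0$ and are trivial around the four holes. It is non-empty and stable under monodromy. It embeds in the fibre of $B_3$, because $S_3$ has trivial centre.

After the holes are filled in, $\rho\in\Xi$ determines a pair of transpositions whose product is a fixed $3$-cycle. There are three such pairs, and a half twist of $z_1$ and $z_2$ permutes them cyclically. Label them by $j(\rho)\in\mathbb{Z}/3$ in this cyclic order, and put
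\[
f(\rho)=e^{2\pi i\,j(\rho)/3}\,\operatorname{sgn}\rho(b_1)\,\operatorname{sgn}\rho(b_2).
\]
A half twist multiplies $f$ by a primitive cube root of unity $t$. Moving a point around a hole multiplies $f$ by $-1$. So $f$ spans a copy of $\bL_{-1,t}$ in the direct image of the constant sheaf of $B_3$, and the Hermitian pairing is positive on it.

The group $\Gamma_\Sigma$ fixes each $\rho\in\Xi$ when the $z_i$ lie near the outer boundary, because $\rho$ is trivial around the holes. By Lemma \ref{lem:open}, $\Hb(C_2(\Sigma),\bL_{-1,t})$ is a $\Gamma_\Sigma$-subquotient of $\bH'\otimes\C$. The group acts on it through the pure braid group, up to scalars of finite order. The braid $\sigma_1^2\sigma_3^2$ is the image of a multitwist, so Proposition \ref{prop:LK} applies.
\end{proof}

\section{Parabolic Higgs bundles}\label{sec:higgs}

\subsection{Fixed points of the scaling action}

Let $G$ be semisimple, and let $K$ be the canonical bundle of $X$. At each point of $D$ fix a rational weight in the interior of the fundamental alcove. A \emph{parabolic Higgs bundle} consists of a $G$-bundle $\mathcal{E}$, a Borel reduction at each point of $D$, and a section $\varphi$ of $\ad\mathcal{E}\otimes K(D)$ whose residues lie in the nilradicals. The stable ones form a smooth separated Deligne--Mumford stack $\M(G)$ with quasi-projective coarse space (\cite{Si94}, \cite{KSZ}). The group $\C^\times$ acts by scaling $\varphi$.

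We call the weights \emph{small} if they contribute less than $1$ in absolute value to the parabolic degree of every bundle of parabolic subalgebras $\fp\subset\ad\mathcal{E}$.

We recall the description of the fixed locus due to Hitchin and Simpson. A stable object is fixed if and only if there is a parabolic section $\eta$ of $\ad\mathcal{E}$ with $[\eta,\varphi]=\varphi$. This section is unique, since a stable object has no infinitesimal automorphisms. It is semisimple with rational eigenvalues, and its conjugacy class is locally constant on the fixed locus.

So fix a rational cocharacter $\eta$, with centralizer $L$ and eigenspaces $\fg_j\subset\fg$. The stable objects with a compatible reduction to $L$ for which $\varphi$ takes values in $\fg_1$ form an open and closed substack of the fixed locus. To test stability of such an object, it is enough to consider invariant subobjects that are graded by $\eta$. Indeed, passing to the limit under the grading does not decrease the parabolic degree.

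We use the classical dictionary for binary quadratic forms. Let $V$ be a bundle of rank two, and let $Q$ be a quadratic form on $V$ with values in a line bundle $A$ and with reduced discriminant. The zero locus of $Q$ in $\mathbb{P}(V)$ is a smooth double cover $\pi:S\to X$, branched along the discriminant. If $\mathcal{L}$ is the tautological quotient line bundle on $S$, then $V=\pi_*\mathcal{L}$, $A\cong\Nm\mathcal{L}$, and $Q$ is the norm form. Conversely, every pair $(S,\mathcal{L})$ arises in this way. If $S$ is connected, $Q$ does not vanish identically on any line subbundle of $V$.

\subsection{Symplectic groups}

For $G=\Sp_{2n}$, the weights at a point of $D$ are $\pm a_1,\dots,\pm a_n$, with $\tfrac12>a_1>\dots>a_n>0$. They may depend on the point.

\begin{prop}\label{prop:sp}
Let $n\geq2$, and let the data of \S\ref{subsec:double} be of kind \textup{(a)} or \textup{(b)}. Assume that $g\geq2$ or $n=2$. Then the fixed locus of $\M(\Sp_{2n})$ has an open substack $U$ such that $\bH_\alpha$ is a subquotient of $H^{\alpha+\beta}(U)$.
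\end{prop}

\begin{proof}
Consider symplectic bundles $V\oplus E_0\oplus V^*$, with $V$ of rank two, on which $\eta$ has eigenvalues $-\tfrac12,0,\tfrac12$. Then $L=\GL_2\times\Sp_{2n-4}$, and the Higgs field is a symmetric map $Q:V\to V^*\otimes K(D)$.

Give $E_0$ the weights $\pm a_3,\dots,\pm a_n$, and take it to be a stable parabolic symplectic bundle. Such bundles exist when $g\geq2$, and $E_0=0$ when $n=2$. Give $V$ the weights
\[
(a_1,a_2)\ \text{at }D_0,\qquad(a_1,-a_2)\ \text{at }D_J,\qquad(a_2,-a_1)\ \text{at }D_I .
\]
The first weight, which is positive, sits on the flag line $\ell_p\subset V_p$.

The residue of $Q$ can pair two weights only if their sum is negative. So $Q$ is a quadratic form with values in $K(D_I+D_J)$. The line $\ell_p$ is isotropic for $p\in D_I$, and lies in the kernel of $Q$ for $p\in D_J$.

Impose the open condition that the discriminant of $Q$ consists of $D_J$ and $\beta$ distinct points outside $D_I\cup D_J$. Then $(V,Q)$ corresponds to a double cover $S$ and a line bundle $\mathcal{L}$ with an isomorphism $\Nm\mathcal{L}\cong K(D_I+D_J)$. At $D_J$ the flag line is determined. At $D_I$ it is a choice of a point of $S$. At $D_0$ it is arbitrary.

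We check that all these objects are stable. A graded invariant isotropic subbundle has the form $F'\oplus F_0\oplus F''$. The form $Q$ vanishes on $F'\subset V$, so $F'=0$. The subbundle $F_0\subset E_0$ is isotropic, so it is zero or has negative parabolic degree. It remains to show that $V$ and all its quotient line bundles have positive parabolic degree, since a non-zero $F''$ is dual to one of them.

Put $m=|D_I|+|D_J|$. Then $\deg V=2g-2+m-(|D_J|+\beta)/2$. The weights of $V$ add up to at least $-|D_I|/2$, so its parabolic degree is at least $2g-2+(m-\beta)/2>0$.

Let $\ell\subset V$ be a line subbundle that meets the flag line at $r$ points of $D_I\cup D_J$. The non-zero section $Q|_\ell$ vanishes at those points, so $2\deg\ell\leq2g-2+m-r$. The weight of $V/\ell$ exceeds $-\tfrac12$ at those points and is positive at all other points of $D$. So the parabolic degree of $V/\ell$ is at least
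\[
\deg V-\deg\ell-\frac r2\ \geq\ g-1+\frac{|D_I|-\beta}{2}\ >\ 0 .
\]

We have thus found an open substack $U=U_1\times U_0$ of the fixed locus, where $U_0$ is the non-empty stack of the bundles $E_0$. The stack $U_1$ is an iterated $\mathbb{P}^1$-bundle over a $\mu_2$-gerbe over a family $P_1\to B$ of torsors under the Prym varieties of $S\to X$. These torsors are connected because the covers are ramified, and their cohomology is $\Lambda^*\bV$. By the degeneration of the Leray spectral sequence, $H^\beta(B,\Lambda^\alpha\bV)$ is a subquotient of $H^{\alpha+\beta}(P_1)$. The latter embeds in $H^{\alpha+\beta}(U)$.
\end{proof}

\subsection{Adjoint groups}

Let $G$ be simple, adjoint and not of type $A$. We single out a node $i_0$ of the Dynkin diagram and a set $Z$ of its neighbours.
\begin{itemize}
\item If the diagram is simply laced, $i_0$ is the branch node and $Z$ consists of its three neighbours.
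\item Otherwise, $i_0$ is the long end of the multiple bond and $Z$ consists of its short end.
\end{itemize}
Let $\eta$ take the value $0$ on the simple roots in $Z$ and the value $1$ on the others. Then $2\eta$ is the weighted Dynkin diagram of an even nilpotent orbit \cite{CM}, listed in the table below.

The derived algebra of $L$ is $\prod_{a\in Z}\mathfrak{sl}(V_a)$, with $\dim V_a=2$. The space $\fg_1$ is a sum of irreducible $L$-modules $\fg_1^{(i)}$, one for each node $i\notin Z$, and the centre of $L$ scales them independently. For $i\neq i_0$, the module $\fg_1^{(i)}$ is $V_a$ if $i$ is adjacent to some $a\in Z$, and is one-dimensional otherwise.
\[
\begin{array}{c|c|c|c}
G & \text{orbit} & \fg_1^{(i_0)} & \text{summands of the form }V_a\\ \hline
B_n\ (n\geq2) & [2n-1,1,1] & \Sym^2V_1 & 0\\
C_n\ (n\geq3) & [2n-2,2] & \Sym^2V_1 & 1\\
F_4 & F_4(a_1) & \Sym^2V_1 & 1\\
D_n\ (n\geq4) & [2n-5,3,1,1] & V_1\otimes V_2\otimes V_3 & 0\text{ or }1\\
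E_n & E_n(a_3) & V_1\otimes V_2\otimes V_3 & 2\\
G_2 & G_2(a_1) & \Sym^3V_1 & 0
\end{array}
\]

An element $\varphi\in\fg_1$ determines a binary form $Q_a$ on each $V_a$. It is the component of $\varphi$ in $\fg_1^{(i_0)}$ when that module is a symmetric power. For a tensor in $V_1\otimes V_2\otimes V_3$ it is the determinant of the contraction with a vector, as in \cite{Bh}.

Consider the set where $Q_a$ has distinct roots, the components in the summands $V_a$ are not roots of $Q_a$, and the one-dimensional components are non-zero. From the table, this open set is a single $L$-orbit. Each of its elements $e$ therefore belongs to an $\mathfrak{sl}_2$-triple $(e,2\eta,e')$.

Given an $L$-bundle, we keep the notation $\fg_j$ and $\mathbb{P}(V_a)$ for the associated bundles on $X$. We write $\mu$ for the slope of a bundle and $\mu_{\max}$ for the largest slope of a subbundle.

\begin{lem}\label{lem:stable}
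There is a constant $C$, depending only on $G$, with the following property. Let $\mathcal{E}$ be an $L$-bundle on $X$, let $\varphi\in H^0(\fg_1\otimes K)$, and let $b\geq1$. Suppose that:
\begin{enumerate}
\item $\varphi$ lies generically in the open orbit, and each $Q_a$ is irreducible over $\C(X)$;
\item $|\mu(\fg_1^{(i)}\otimes K)|\leq b$ for all $i$, and $\mu_{\max}(V_a)-\mu(V_a)\leq b$ for all $a$.
\end{enumerate}
If $g\geq Cb$, then $\deg\fp<0$ for every bundle $\fp\subset\ad\mathcal{E}$ of proper parabolic subalgebras that contains $\varphi$.
\end{lem}

\begin{proof}
We may assume that $\fp=\bigoplus\fp_j$ is graded. Over $\C(X)$, complete $\varphi$ to an $\mathfrak{sl}_2$-triple $(\varphi,2\eta,\varphi')$. The maps $(\ad\varphi)^{2j}:\fp_{-j}\to\fp_j$ are injective for $j>0$, so $\sum_jj\rk\fp_j\geq0$.

Suppose that equality holds. Then $\fp$ is stable under the triple, and hence contains it. The triple lies in a Levi subalgebra of $\fp$ defined over $\C(X)$. So it is centralized by a non-trivial cocharacter defined over $\C(X)$, which takes values in $L$. This cocharacter preserves the roots of $Q_a$ in $\mathbb{P}(V_a)$, which are not rational, so it acts trivially on each $\mathbb{P}(V_a)$. It is therefore central in $L$. As it fixes every component of $\varphi$, it is trivial. This contradiction shows that $\sum_jj\rk\fp_j\geq1$.

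Each irreducible summand of $\fg_j$ is a tensor product of a line bundle and symmetric powers of the $V_a$. Its slope is $\sum_im_i\,\mu(\fg_1^{(i)})$, where the $m_i$ are bounded integers with sum $j$. By (2), $\mu_{\max}(\fg_j)\leq-(2g-2)j+C'b$, with $C'$ depending only on $G$. Hence $\deg\fp\leq-(2g-2)+C'b\dim G$.
\end{proof}

\begin{prop}\label{prop:adjoint}
There is a constant $C$, depending only on $G$, such that the following holds for small weights.
\begin{enumerate}
\item If $G\neq G_2$ and $g\geq C\alpha$, then the fixed locus of $\M(G)$ has an open substack $U$ such that the Hodge structure $\bH_\alpha$ of kind \textup{(a)} is a subquotient of $H^{\alpha+2}(U)$.
\item If $G=G_2$ and $g\geq C$, then it has an open substack $U$ such that $\bH'$ is a subquotient of $H^2(U)$.
\end{enumerate}
\end{prop}

\begin{proof}
We first dispose of the punctures. At each point of $D$, use Borel subalgebras that contain $\eta$ and $\fg_j$ for all $j<0$. Their nilradicals meet $\fg_1$ trivially, so $\varphi$ has no poles, and these Borel reductions form a flag bundle for $L$. As the weights are small, a stable Higgs bundle remains stable for all such reductions. Pullback to a flag bundle is injective on cohomology, so we may assume that $D=\emptyset$.

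(2) Here $L\cong\GL_2$, and $\fg_1\cong\Sym^3V_1\otimes\det V_1^{-1}$. Replacing $V_1$ by $V_1\otimes K$ identifies the pairs $(\mathcal{E},\varphi)$ with twisted binary cubic forms on $X$, that is, with triple covers of $X$ \cite{Mi}. The discriminant is the branch divisor. So $B_3$ is an open substack of the stack of such pairs.

On $B_3$ the discriminant has degree two, so $\mu(\fg_1\otimes K)=\tfrac12$. The cubic is irreducible, so it does not vanish on any line subbundle, and this gives $\mu_{\max}(V_1)-\mu(V_1)\leq\tfrac16$. By Lemma \ref{lem:stable} all these objects are stable. Take $U=B_3$.

(1) Let $P\to B$ be the even-degree component of $\Pic(S)/\Pic(X)$. It is a family of torsors under the abelian varieties $\mathrm{Jac}(S)/\mathrm{Jac}(X)$, whose cohomology is $\Lambda^*\bV$. Let $U$ be the open substack of stable pairs $(\mathcal{E},\varphi)$ for which the discriminant of $Q_1$ consists of two distinct points and the associated line bundle $\mathcal{L}$ has even degree. The bundle $V_1$ is only defined up to a twist, but $(S,\mathcal{L})$ gives a well-defined morphism $U\to P$.

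Let $Y\to B$ be the relative $\alpha$-th symmetric power of the curve $S$. We lift the Abel map $Y\to P$ to $U$. Since $G$ is adjoint, an $L$-bundle can be specified by choosing bundles $V_a$ of rank two and an arbitrary line bundle twist of each $\fg_1^{(i)}$. For an effective divisor $R$ of degree $\alpha$ on $S$, make the following choices.
\begin{itemize}
\item If $Z$ has one element, let $V_1=\pi_*\mathcal{O}(R)$, and let the $i_0$-component of $\varphi$ be the norm form, a section of $\Sym^2V_1^*\otimes\mathcal{O}(\pi_*R)$.
\item If $Z$ has three elements, let $V_1=V_3=\pi_*\mathcal{O}(R)$ and $V_2=\pi_*\mathcal{O}_S$. Let the $i_0$-component of $\varphi$ be multiplication, a section of $V_1^*\otimes V_2^*\otimes V_3$.
\item For $i\neq i_0$, let $\fg_1^{(i)}\otimes K$ be $V_a$ or $\mathcal{O}_X$, with its canonical section $1$.
\end{itemize}
In both cases $Q_1$ is the norm form of $\mathcal{O}(R)$. The field $\varphi$ lies generically in the open orbit, and the forms $Q_a$ are irreducible because $S$ is connected.

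If $\mathcal{L}$ has degree $e$, then $\pi_*\mathcal{L}$ has degree $e-1$, and its line subbundles have degree at most $e/2$. So condition (2) of Lemma \ref{lem:stable} holds with $b=\alpha$. For $g\geq C\alpha$ we obtain morphisms $Y\to U\to P$ whose composite is the Abel map.

On each fibre over $B$, the pullback $\Lambda^\alpha\bV\to H^\alpha(\Sym^\alpha S)$ is injective \cite{Mac}. By semisimplicity it is a split injection of local systems. The Leray spectral sequences of $P\to B$ and $Y\to B$ both degenerate. Hence $H^2(B,\Lambda^\alpha\bV)$ is a subquotient of the image of $H^{\alpha+2}(P)\to H^{\alpha+2}(Y)$. This map factors through $H^{\alpha+2}(U)$, which completes the proof.
\end{proof}

\section{Complexity of $\M(G)$}\label{sec:main}

\subsection{Main theorems}

\begin{proof}[Proof of Theorem A]
Choose data as in \S\ref{subsec:double}, of kind (a) or (b) according to the hypothesis. The fibre of $\bH_\alpha$ at $(X,D)$ is pure of weight $\alpha+\beta$. By Proposition \ref{prop:sp} and Lemma \ref{lem:torus}, it lies in $\mathcal{H}_c$, where $c=c(\M(\Sp_{2n}))$. By Proposition \ref{prop:criterion}, every multitwist then has height at most $2c$ on $\bH_\alpha$. Proposition \ref{prop:double} gives $2c\geq2\alpha$.
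\end{proof}

\begin{proof}[Proof of Theorem B]
Suppose first that $G\neq G_2$. The same argument, with Proposition \ref{prop:adjoint}(1) in place of Proposition \ref{prop:sp}, gives $c(\M(G))\geq\alpha$ for every even $\alpha\geq2$ with $g\geq\max(C\alpha,\alpha+3)$. Take $\alpha$ as large as possible and enlarge the constant.

For $G=G_2$, Proposition \ref{prop:adjoint}(2) and Lemma \ref{lem:torus} show that the fibre of $\bH'$ lies in $\mathcal{H}_{c(\M(G))}$. Propositions \ref{prop:criterion} and \ref{prop:triple} give $2c(\M(G))\geq4$.
\end{proof}

\subsection{Generators and formulas}

For generic weights every semistable object is stable. The Hitchin map is then proper, and the scaling action contracts $\M(G)$ to a proper substack. So $H^j(\M(G))$ is pure of weight $j$, and no cancellation occurs in the class of $\M(G)$ in the Grothendieck ring of Hodge structures.

\begin{cor}\label{cor:type}
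Let $G$ be simple and adjoint, let $k\geq1$, and let the weights be small and generic. Then $c(\M(G))\leq1$ for all $(X,D)$ if and only if $G$ is of type $A$.
\end{cor}

\begin{proof}
The cohomology of each component of $\M(\mathrm{PGL}_n)$ embeds in that of a component of $\M(\GL_n)$. The motivic class of the latter is an expression in the symmetric powers of $X$ and the Lefschetz class \cite{FSS}. By purity its cohomology lies in $\mathcal{H}_1$. The converse is Theorem B.
\end{proof}

\begin{cor}\label{cor:markman}
Let $Y_1,\dots,Y_r$ be smooth projective varieties of dimension less than $c(\M(G))$, and take any collection of algebraic classes on the products $\M(G)\times Y_i$. Their K\"unneth components do not generate the ring $H^*(\M(G))$. In particular, in the situation of Theorem A or B, this ring is not generated by classes coming from $X$, from its finite covers, or from any other curves.
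\end{cor}

\begin{proof}
An algebraic class of codimension $m$ defines a morphism of mixed Hodge structures $H^*(Y_i)^\vee(-m)\to H^*(\M(G))$, whose image is spanned by its K\"unneth components. The subring generated by these images is a quotient of a tensor construction on the $H^*(Y_i)$. So it lies in $\mathcal{H}_d$, where $d=\max\dim Y_i<c(\M(G))$.
\end{proof}

\begin{cor}\label{cor:formula}
Let the weights be generic, and let $d<c(\M(G))$. The class of $\M(G)$ in the Grothendieck ring of Hodge structures does not lie in the subring spanned by $\mathcal{H}_d$. In particular, in the situation of Theorem A or B, it is not a polynomial in the Lefschetz class and the classes of curves and their symmetric powers.
\end{cor}

\begin{proof}
By purity, every simple constituent of $H^*(\M(G))$ occurs in this class with non-zero coefficient. By the definition of complexity and Poincar\'e duality, one of them does not lie in $\mathcal{H}_d$.
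\end{proof}

\begin{rem}
In case (b), the Hodge structure $\bH_\alpha$ has odd weight $\alpha+1$. So the generic unitary parabolic $\Sp_4$-character varieties of a sphere with at least nine punctures have non-zero cohomology in odd degree. For $\GL_n$ the cohomology in genus zero is concentrated in even degrees \cite{Me}.
\end{rem}

\end{document}
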